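\documentclass[11pt]{amsart}

\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{propo}{Proposition}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}

\theoremstyle{remark}
\newtheorem{defi}{Definition}

\newcommand{\A}{\mathcal{A}}
\newcommand{\T}{\mathbb{T}}

\begin{document}

\title[Subsequences of Pad\'e approximants without spurious poles]
{Subsequences without spurious poles in the rows and the diagonal of the Pad\'e table}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Pad\'e approximation, spurious poles, Baker--Graves-Morris conjecture, Baker--Gammel--Wills conjecture, incomplete Pad\'e approximation}

\subjclass[2020]{Primary 41A21; Secondary 41A28, 30E10, 30D35}

\begin{abstract}
We prove the conjecture of Baker and Graves-Morris up to a logarithmic factor. For every $f$ and every $m$, a subsequence of the $m$th row of the Pad\'e table converges locally uniformly, away from the poles of $f$, in the disk of radius $c_\varepsilon R_m(f)/\log^{2+\varepsilon}(m+1)$, where $R_m(f)$ is the radius of $m$-meromorphy. The same method proves the Baker--Gammel--Wills conjecture for all functions meromorphic in the plane with $\liminf \log\log T(r,f)/\log r<1$. For an arbitrary analytic germ, it gives infinitely many diagonal approximants with no poles in $|z|\le(\log n)^{-1-\varepsilon}$.
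\end{abstract}

\maketitle

\section{Introduction}
Let
\[
f(z)=\sum_{n=0}^\infty \phi_n z^n
\]
be a power series with positive radius of convergence. We write $D_m(f)$ for the largest disk about the origin in which $f$ continues meromorphically with at most $m$ poles, and $R_m(f)$ for its radius. Zeros and poles are always counted with multiplicity. The following notion is due to Cacoq, de la Calle Ysern and L\'opez Lagomasino \cite{CCL}.

\begin{defi}
Let $n\ge m\ge m^*\ge0$. An incomplete Pad\'e approximant of type $(n,m,m^*)$ of $f$ is a quotient $R_{n,m}=P/Q$ of polynomials such that
\begin{itemize}
\item[a.1)] $\deg P\le n-m^*$, \quad $\deg Q\le m$, \quad $Q\not\equiv0$,
\item[a.2)] $Qf-P=O(z^{n+1})$.
\end{itemize}
\end{defi}

For $m^*=m$ the quotient is unique and is the Pad\'e approximant $\pi_{n,m}$. In this notation the $m$th row of the table is $\{\pi_{n,m}\}_{n\ge m}$ and the diagonal is $\{\pi_{2n,n}\}_{n\ge0}$. The $k$th component of an Hermite-Pad\'e approximant with multi-index $\mathbf m$ is an incomplete approximant of type $(n,|\mathbf m|,m_k)$.

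If $f$ has exactly $m$ poles in $D_m(f)$, the theorem of Montessus de Ballore \cite{Mon} gives uniform convergence of the $m$th row on compact subsets of $D_m(f)$ that avoid those poles. Converses and extensions to systems of functions can be found in \cite{gon2,CCL,CCL2}. For a general $f$ some poles of the approximants have nothing to converge to. These spurious poles may destroy uniform convergence, and one can only hope to avoid them along a subsequence. Beardon \cite{Bea} showed that this is possible when $m=1$. Baker and Graves-Morris \cite{BGM} conjectured that, if $f$ is analytic in a disk, then every row has a subsequence converging locally uniformly in that disk. The following answer was given in \cite{BGS}.
\vspace{0.2cm}

\noindent{\bf Buslaev--Gonchar--Suetin Theorem.} {\em For each $m$ there is $c_m>0$ such that, whenever $f$ is analytic in $|z|<R\le\infty$, a subsequence of $\{\pi_{n,m}\}_{n\ge m}$ converges to $f$ locally uniformly in $|z|<c_mR$. One cannot take $c_2=1$.}
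\vspace{0.2cm}

What remains is to decide how much of the disk is lost as $m$ grows. The corresponding question for the diagonal is older \cite{BGW}.
\vspace{0.2cm}

\noindent{\bf Baker--Gammel--Wills Conjecture.} {\em If $f$ is meromorphic in a disk about the origin and analytic at the origin, then a subsequence of $\{\pi_{2n,n}\}$ converges to $f$ uniformly on the compact subsets of that disk which contain no pole of $f$.}
\vspace{0.2cm}

For finite disks this was disproved by Lubinsky \cite{Lub03}, and for analytic functions by Buslaev \cite{Bus}; see also the survey \cite{ABMS}. For functions meromorphic in the whole plane, the full diagonal converges in capacity \cite{Pom}. The published cases of the conjecture for entire functions that we know of cover a residual set, functions with special structure, and functions of order zero whose coefficients decay like $q^{n^2}$ with $q$ small \cite{Lub85,Lub89}.

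The purpose of this paper is to show that very little is lost in either problem. We obtain three results.
\begin{itemize}
\item One can take $c_m=c_\varepsilon/\log^{2+\varepsilon}(m+1)$, with $R_m(f)$ in place of $R$ (Theorem \ref{rows}). We know of no earlier bound that decays more slowly than every power of $m$. The theorem also covers incomplete approximants, and hence rows of Hermite-Pad\'e approximants.
\item The Baker--Gammel--Wills conjecture holds for every function meromorphic in $\mathbb C$ whose Nevanlinna characteristic satisfies $T(r,f)\le\exp(r^{\beta})$, for some $\beta<1$, along a sequence $r\to\infty$ (Theorem \ref{plane}). For entire functions this allows doubly exponential growth, with no regularity assumption on the coefficients.
\item For every $f$ analytic at the origin, infinitely many $\pi_{2n,n}$ have no poles in $|z|\le(\log n)^{-1-\varepsilon}$ (Theorem \ref{germ}).
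\end{itemize}

All three follow from Proposition \ref{main}. Roughly, it says that if the error decreases by a factor $e^{-BN}$ over $N$ consecutive approximants, and $\log N$ is somewhat smaller than $e^{B/2}$, then one of these approximants has no spurious poles. The proof rests on the fact that the cross ratio of four approximants is a rational function whose degree depends only on how far apart their indices are. We locate the good index by shrinking an interval of indices about $\log N$ times, and each step discards only a set of circles of size about $e^{-B/2}$.

Several ingredients are borrowed. The use of Cartan's lemma follows \cite{Pom,gon}, and the final count of zeros is related to Lubinsky's exact interpolation \cite{Lub18}. Products of singular values were brought into rational approximation by Parfenov \cite{Par}. Touching a function by parabolas is a standard device for elliptic equations \cite{CC}, and the passage between scales is reminiscent of the avalanche principle \cite{GS}.

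Section \ref{aux} collects auxiliary estimates and Section \ref{chains} proves Proposition \ref{main}. The three theorems are proved in Section \ref{seq}. Section \ref{ex} gives examples and says what is left open.

\section{Estimates in $\sigma$-content}\label{aux}
The content $\sigma(E)$ of a set $E\subset\mathbb C$ is the infimum of the sums of the radii of countable families of disks that cover $E$. A sequence $\varphi_n$ converges to $\varphi$ in $\sigma$-content in a domain if $\sigma\{z\in F:|\varphi_n(z)-\varphi(z)|>\epsilon\}\to0$ for every compact subset $F$ and every $\epsilon>0$. We use the following part of a lemma from \cite{gon}.
\vspace{0.2cm}

\noindent{\bf Gonchar's Lemma.} {\em Let $\varphi_n\to\varphi$ in $\sigma$-content in a domain, where $\varphi$ is meromorphic with exactly $k$ poles and each $\varphi_n$ is meromorphic with at most $k$ poles. Then $\varphi_n\to\varphi$ uniformly on compact subsets that contain no pole of $\varphi$.}
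\vspace{0.2cm}

Cartan's lemma \cite[Chapter I]{Lev} states that a monic polynomial $q$ of degree $\nu\ge1$ satisfies $\sigma\{|q|\le\epsilon^\nu\}\le2e\epsilon$.

Let $\A=\{1\le|z|\le2\}$, and let $\T$ be the unit circle with normalized arc length. A set of content at most $\epsilon$ meets $\T$ in measure at most $\epsilon$. The radii $r$ for which it meets the circle $|z|=r$ form a set of measure at most $2\epsilon$.

The degree of a rational function is the larger of the degrees of its numerator and denominator in lowest terms. For rational $u$ put
\[
[u]=\int_\T\log|u|,\qquad [0]=-\infty,\qquad[\infty]=+\infty .
\]
Thus $[z-\zeta]=\log\max\{1,|\zeta|\}$. We call $u$ \emph{$\epsilon$-small} if $|u|\le\epsilon$ on $\A$ outside a set of content at most $\epsilon$.

\begin{lem}\label{cartan}
Let $u\not\equiv0$ be rational, of degree at most $D$, where $D\ge1$, with at most $\nu$ poles in $\mathbb C\setminus\{0\}$.
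\begin{itemize}
\item[a)] For $t\ge0$ we have $\log|u|\le[u]+3D+\nu t$ on $\A$ outside a set of content at most $6e^{-t}$. In particular, $u$ is $6e^{-t}$-small if $[u]\le-3D-(\nu+1)t$.
\item[b)] $[1-u]\le\max\{[u],0\}+8D$.
\item[c)] If $u$ is $\epsilon$-small and $\epsilon\le1/2$, then $|[1-u]|\le30D\epsilon\log(1/\epsilon)$.
\end{itemize}
\end{lem}

\begin{proof}
For $z\in\A$, the quotient $|z-\zeta|/\max\{1,|\zeta|\}$ is at most $3$. It is at least $1/3$ if $\zeta=0$ or $|\zeta|\ge3$, and at least $|z-\zeta|/3$ otherwise. Hence $\log|u|\le[u]+2D\log3-\log|q|$, where $q$ is the monic polynomial whose zeros are the poles of $u$ in $0<|\zeta|<3$. Cartan's lemma gives a).

Applying a) to $u$ and $1/u$, we see that $|\log|u|-[u]|>D(3+t)$ on a subset of $\T$ of measure at most $12e^{-t}$. Integrating this bound for $t\ge\log(12/\epsilon)$ gives
\begin{equation}\label{int}
\int_E\bigl|\log|u|-[u]\bigr|\le D\epsilon\bigl(4+\log(12/\epsilon)\bigr)
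\end{equation}
for every $E\subset\T$ of measure at most $\epsilon\le1$. Part b) follows from \eqref{int} with $\epsilon=1$ and the inequality $|1-u|\le2\max\{1,|u|\}$.

For c), let $E=\{z\in\T:|u(z)|>\epsilon\}$, with measure $|E|\le\epsilon$. Then
\[
(1-|E|)\,[1-u]=\int_{\T\setminus E}\log|1-u|+\int_E\bigl(\log|1-u|-[1-u]\bigr).
\]
The first integral is at most $2\epsilon$ in modulus. To the second we apply \eqref{int} with $1-u$ in place of $u$.
\end{proof}

Part b) implies that
\begin{equation}\label{diff}
[\varphi\pm\psi]\le\max\{[\varphi],[\psi]\}+8D\qquad\text{if }\deg(\varphi/\psi)\le D.
\end{equation}

We also need some facts about monotone functions.

\begin{defi}
Let $\tau:\mathbb R\to\mathbb R$ be nonincreasing. A triple $(\lambda,h,C)$, with $h,C>0$, is \emph{admissible} for $\tau$ if there is $p\in\mathbb R$ such that
\[
S(x):=\int_0^x\bigl(p-\tau(\lambda+s)\bigr)\,ds\le\frac{x^2}{2C},\qquad|x|\le h.
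\]
It is \emph{$\theta$-regular} if, in addition, $|\tau(\lambda+x)-p+x/C|\le\theta h/C$ for $|x|\le h$.
\end{defi}

\begin{lem}\label{mono}
Let $\tau$ and $\tau'$ be nonincreasing.
\begin{itemize}
\item[a)] If $(\lambda,h,C)$ is admissible for $\tau$, then $|\tau(\lambda+x)-p|\le2|x|/C$ for $0<|x|\le h/2$.
\item[b)] If $\tau(\mu-H)-\tau(\mu+H)\le N$, with $H,N>0$, and $0<\eta<1$, then $(\lambda,\eta H,2(1-\eta)H/N)$ is admissible for $\tau$ for some $\lambda$ with $|\lambda-\mu|\le(1-\eta)H$.
\item[c)] Let $(\lambda,h,C)$ be admissible for $\tau$, let $0<\delta\le1/4$, and suppose that
\begin{equation}\label{sandwich}
\tau(x+\delta h)\le\tau'(x)\le\tau(x-\delta h),\qquad|x-\lambda|\le h/4.
\end{equation}
Then $(\lambda',h/8,C/(1+512\delta))$ is admissible for $\tau'$ for some $\lambda'$ with $|\lambda'-\lambda|\le h/8$.
\item[d)] Let $(\lambda,h,C)$ be admissible for $\tau$, let $0<\theta\le1$, and put $\gamma=\theta^2/128$. Then either $(\lambda,h/4,C)$ is $\theta$-regular, or $(\lambda',\gamma h,(1+\gamma)C)$ is admissible for some $\lambda'$ with $|\lambda'-\lambda|\le h/4$.
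\end{itemize}
\end{lem}

\begin{proof}
We use the following observation. Suppose that $S(x)-x^2/(2C')$, plus any linear function, attains its maximum over $[x_0-h',x_0+h']$ at $x_0$. Then $(\lambda+x_0,h',C')$ is admissible.

a) The function $S$ is convex and $S(0)=0$, so the quadratic bound forces $S\ge0$. For $0<x\le h/2$,
\[
0\le S(x)\le x\bigl(p-\tau(\lambda+x)\bigr)\le S(2x)-S(x)\le2x^2/C .
\]
Negative $x$ are treated in the same way.

b) Form $S$ at the point $\mu$, with $p$ chosen so that $|S'|\le N/2$ on $[-H,H]$. Put $C=2(1-\eta)H/N$. The maximum of $S(x)-x^2/(2C)$ over $[-H,H]$ is attained where $|x|\le CN/2=(1-\eta)H$.

c) Form $S_1$ from $\tau'$ with the same $\lambda$ and $p$. By \eqref{sandwich} and a), for $|x|\le h/4$,
\[
|S_1(x)-S(x)|\le2\delta h\bigl(\tau(\lambda-h/2)-\tau(\lambda+h/2)\bigr)\le4\delta h^2/C.
\]
Let $x_0$ maximize $S_1(x)-(1+512\delta)x^2/(2C)$ on $[-h/4,h/4]$. The maximum is nonnegative, so $256\delta x_0^2\le4\delta h^2$. That is, $|x_0|\le h/8$.

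d) By rescaling we may take $h=C=1$ and $\lambda=0$. Put $g(x)=x^2/2-S(x)\ge0$. Its derivative is $g'(x)=x-p+\tau(x)$, and $g'(x)-x$ is nonincreasing. If the first alternative fails, then $|g'(x_1)|>\theta/4$ for some $|x_1|\le1/4$. Integrate $g'$ over $[x_1-\theta/4,x_1]$ if $g'(x_1)>0$, and over $[x_1,x_1+\theta/4]$ otherwise. In both cases $g(x_1)\ge\theta^2/32=4\gamma$.

By symmetry assume $x_1>0$. By a), $|g'|\le3/2$ on $[-1/2,1/2]$, so $g\ge2\gamma$ on $[x_1,x_1+\gamma]$. The function $g(x)-\gamma(x+1)^2/2$ equals $-\gamma/2$ at $0$, and is larger than this on $[-1/2,0)$ and on $[x_1,x_1+\gamma]$. Its minimum over $[-1/2,x_1+\gamma]$ is therefore attained at some $x_0\in[0,x_1]$. Hence $(x_0,\gamma,1/(1-\gamma))$ is admissible, and $1/(1-\gamma)\ge1+\gamma$.
\end{proof}

\section{Chains of approximants}\label{chains}
In this section $f$ is meromorphic near $|z|\le2$ and analytic at the origin, and $\nu(r)$ is the number of its poles in $|z|<r$. Given polynomials $P_k$ and $Q_k\not\equiv0$, indexed by consecutive nonnegative integers, put
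\[
F_k=Q_kf-P_k,\qquad E_k=F_k/Q_k,\qquad W_{jk}=Q_jP_k-Q_kP_j=Q_kF_j-Q_jF_k.
\]

\begin{defi}
The pairs $(P_k,Q_k)$ form a \emph{chain with defect} $d\in\mathbb Z_+$ if, for some $\kappa\in\{1,2\}$,
\[
F_k=O(z^{\kappa k+1}),\qquad \deg W_{jk}\le\kappa j+k-j+d\quad(j<k).
\]
\end{defi}

Incomplete approximants of type $(k,m,m^*)$ give a chain with $\kappa=1$ and $d=m-m^*$. The approximants $\pi_{2k,k}$ give a chain with $\kappa=2$ and $d=0$. Common factors are not cancelled, and no normality is assumed.

In a chain, $W_{jk}$ is $z^{\kappa j+1}$ times a polynomial of degree less than $k-j+d$. For $a\le b<c\le g$ consider the cross ratio
\[
Y(a,b;c,g)=\frac{W_{ab}W_{cg}}{W_{ac}W_{bg}},\qquad\text{so that}\qquad
1-Y(a,b;c,g)=\frac{W_{ag}W_{bc}}{W_{ac}W_{bg}}.
\]
It is defined when $W_{ac}W_{bg}\not\equiv0$. Two properties are immediate.
\begin{itemize}
\item[b.1)] $Y(a,b;c,g)$ has degree at most $2(g-a+d)$, and fewer than $2(g-a+d)$ poles in $\mathbb C\setminus\{0\}$.
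\item[b.2)] If $[a,b]$ and $[c,g]$ are divided into subintervals, then $1-Y(a,b;c,g)$ is the product of the factors $1-Y(a',b';c',g')$ over all pairs of subintervals, provided that these are defined.
\end{itemize}

A \emph{frame} is a pair $i<l$ with $W_{il}\not\equiv0$, together with a constant $\omega>0$. We put $D=l-i+d$. For $i\le k\le l$, Cramer's rule gives
\begin{equation}\label{cramer}
W_{il}\,(P_k,Q_k,F_k)=W_{kl}\,(P_i,Q_i,F_i)+W_{ik}\,(P_l,Q_l,F_l),
\end{equation}
so $W_{ik}$ and $W_{kl}$ do not both vanish identically. Define
\[
\rho_k=\omega\,W_{kl}/W_{ik},\qquad y_k=[\rho_k],\qquad\tau(x)=\min\{k\ge i:y_k\le x\}.
\]
We call $y_k$ the \emph{level} of $k$. Since $y_i=+\infty$ and $y_l=-\infty$, the function $\tau$ is nonincreasing with values in $(i,l]$. When they are neither $0$ nor $\infty$ identically, the functions $\rho_k$ and $\rho_k/\rho_j=Y(i,j;k,l)$, $j<k$, have degree at most $2D$. If $y_j>-\infty$ and $y_k<+\infty$, then \eqref{cramer} gives
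\begin{equation}\label{wjk}
W_{jk}=\frac{W_{jl}W_{ik}}{W_{il}}\Bigl(1-\frac{\rho_k}{\rho_j}\Bigr).
\end{equation}

\begin{lem}\label{sep}
Let $a\le b<c\le g$ belong to a frame. Suppose that $y_a,y_b\ge\alpha$ and $y_c,y_g\le\beta$, with $\alpha-\beta\ge80D$. Then $Y(a,b;c,g)$ is defined and $[Y(a,b;c,g)]\le\beta-\alpha+80D$.
\end{lem}

\begin{proof}
By \eqref{cramer},
\[
Y(a,b;c,g)=\frac{(1/\rho_b-1/\rho_a)(\rho_c-\rho_g)}{(1-\rho_c/\rho_a)(1-\rho_g/\rho_b)}.
\]
By \eqref{diff}, the numerator has mean at most $\beta-\alpha+32D$. The functions $\rho_c/\rho_a$ and $\rho_g/\rho_b$ are $1/2$-small by Lemma \ref{cartan}\,a). By part c) of that lemma, each factor of the denominator has mean at least $-21D$.
\end{proof}

When the levels decrease almost linearly, we can estimate cross ratios with a precise exponent.

\begin{lem}\label{sharp}
Let $0<\eta<1/10$, $\theta=10^{-4}\eta$ and $K\ge1$. There is $C_0=C_0(\eta,K)$ with the following property. Let $(\lambda,h,C)$ be a $\theta$-regular triple for the function $\tau$ of a frame, with
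\[
C\ge C_0,\qquad D\le Kh/C,\qquad d+1\le\theta h/C,
\]
and put $L(k)=\lambda+C(p-k)$. Let $a\le b<c\le g$ be indices of the frame within distance $3h/(4C)$ of $p$, such that
\[
c-b\ge h/(200C),\qquad y_k\le L(k)+10\theta h\quad\text{for }k=c,g.
\]
Then $Y(a,b;c,g)$ is defined and is $e^{-(1/2-\eta)C}$-small.
\end{lem}

\begin{proof}
Regularity has two consequences in the range considered. First, $\tau(L(k)-2\theta h)>k$, so every index satisfies $y_k>L(k)-2\theta h$. Second, every interval of length $2\theta h/C$ contains an index of the form $k=\tau(x)$, and such an index satisfies $y_k\le L(k)+\theta h$.

Divide each of $[a,b]$ and $[c,g]$ into at most $1/\theta$ intervals of length at most $5\theta h/C$. Use indices of the form $\tau(x)$ as the division points of $[c,g]$. For a pair of subintervals put $Y'=Y(a',b';c',g')$ and $\Lambda=c'-b'\ge h/(200C)$. For large $C_0$, Lemma \ref{sep} shows that $Y'$ is defined and that
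\[
[Y']\le-C\Lambda+12\theta h+80D.
\]
By b.1), $Y'$ has degree at most $2D$, and its number $\nu$ of nonzero poles satisfies $\nu+1\le2\Lambda+22\theta h/C$. Put $t=(1-\eta)C/2$. For large $C_0$,
\[
\eta C\Lambda\ge\eta h/200\ge23\theta h+86D,
\]
and so $[Y']\le-6D-(\nu+1)t$. By Lemma \ref{cartan}\,a), $Y'$ is $6e^{-t}$-small. By b.2), $Y(a,b;c,g)$ is $12\theta^{-2}e^{-t}$-small, which suffices for large $C_0$.
\end{proof}

We now come to the result on which the rest of the paper depends.

\begin{propo}\label{main}
For each $\varepsilon\in(0,1/4)$ there is $B_0=B_0(\varepsilon)$ with the following property. Consider a chain with defect $d$, indices $i_0<l_0$, and numbers $N,B$ such that
\[
N\ge\max\{l_0-i_0,\,d,\,\deg Q_{i_0},\,\deg Q_{l_0}\},\qquad B\ge B_0,\qquad\log N\le e^{(1/2-\varepsilon)B}.
\]
Let $G\sub[1,2]$ have measure at least $1/2$. Suppose that on every circle $|z|=r$, $r\in G$, the function $f$ has no poles and
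\begin{equation}\label{drop}
|E_{l_0}|<e^{-BN}|E_{i_0}|<\infty .
\end{equation}
Then there are an index $k\in(i_0,l_0]$ and a radius $r\in G$ such that $Q_k$ has at most $\nu(r)+2d$ zeros in $|z|<r$.
\end{propo}

\begin{proof}
Put $\eta=\varepsilon/3$, $\theta=10^{-4}\eta$ and $\gamma=\theta^2/128$. The constants $K$ and $c$ below depend only on $\eta$, and $B_0$ is large in terms of them.

\medskip
\noindent\emph{Step 1. The construction.} We build nested frames, and stop at the first one with $l-i\le d+1$. Each earlier frame is given an admissible triple, and the two together are called a \emph{stage}. Every triple is produced by Lemma \ref{mono}\,d). We call the stage \emph{regular} if the first alternative there was used, and \emph{irregular} otherwise.

The first frame is $(i_0,l_0)$ with $\omega=1$; note that $W_{i_0l_0}\not\equiv0$ by \eqref{drop}. Put
\[
\mu=[Q_{l_0}/Q_{i_0}]-BN/2,\qquad H=(1-\eta)BN/2 .
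\]
Apply Lemma \ref{mono}\,b) and then Lemma \ref{mono}\,d). This gives a triple $(\lambda,h,C)$ with $C\ge(1-\eta)^2B$, $h/C\le N$ and $[\lambda-h,\lambda+h]\subset[\mu-H,\mu+H]$.

Given a stage with frame $(i,l)$ and triple $(\lambda,h,C)$, set
\[
i'=\tau(\lambda+h/2)-1,\qquad l'=\tau(\lambda-h/2),\qquad u=\rho_{l'},\qquad v=1/\rho_{i'}.
\]
Then $i\le i'<l'\le l$, $[u]\le\lambda-h/2$ and $[v]<-\lambda-h/2$. By Lemma \ref{mono}\,a),
\begin{equation}\label{length}
l'-i'\le2h/C+1.
\end{equation}
Since $uv\not\equiv1$, \eqref{wjk} shows that $W_{i'l'}\not\equiv0$. We make $(i',l')$ a frame by choosing $\omega'$ so that $w=(\omega'/\omega)W_{il'}/W_{i'l}$ has $[w]=0$. Quantities of the new frame carry a prime. For $i'\le k\le l'$ with $y_k$ finite, \eqref{wjk} gives
\begin{equation}\label{change}
\rho_k'=w\,\rho_k\,\frac{1-u/\rho_k}{1-v\rho_k},\qquad
y_k'=y_k+[1-u/\rho_k]-[1-v\rho_k].
\end{equation}
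If $y_k=+\infty$ then $\rho'_k=-w/v$, and if $y_k=-\infty$ then $\rho_k'=-wu$.

In Steps 2 and 3 we prove \eqref{sandwich} with a small $\delta$. Parts c) and d) of Lemma \ref{mono} then provide the next triple. With $C_1=C/(1+512\delta)$, it has one of the two forms
\begin{equation}\label{next}
\begin{array}{lll}
(\lambda',\,h/32,\,C_1),&|\lambda'-\lambda|\le h/8&\text{(regular)},\\[2pt]
(\lambda',\,\gamma h/8,\,(1+\gamma)C_1),&|\lambda'-\lambda|\le5h/32&\text{(irregular)}.
\end{array}
\end{equation}
If the construction continues, then $l'-i'\ge d+2$, so $D'\le2(l'-i'-1)\le4h/C$ by \eqref{length}. At the first stage $D\le2N$. Consequently there is $K\ge1$ such that at every stage
\begin{equation}\label{D}
D\le Kh/C.
\end{equation}
We assume for now that $C\ge B/2$ at the present and all earlier stages. Step 4 confirms this by induction.

\medskip
\noindent\emph{Step 2. A rough comparison of levels.} By Lemma \ref{cartan}\,a) and \eqref{D}, there is $c\in(0,1)$ such that, for $i'\le k\le l'$,
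\begin{equation}\label{rough}
\begin{array}{ll}
u/\rho_k\ \text{ is $e^{-cC}$-small}&\text{if }y_k\ge\lambda-3h/8,\\[2pt]
v\rho_k\ \text{ is $e^{-cC}$-small}&\text{if }y_k\le\lambda+3h/8.
\end{array}
\end{equation}
Indeed, in each case the mean is at most $-h/8$. In particular, $uv$ is $e^{-cC}$-small.

If one of these functions is $\epsilon$-small, with $e^{-C}\le\epsilon\le1/2$, then by Lemma \ref{cartan}\,c) and \eqref{D} its term in \eqref{change} is at most $60K\epsilon h$ in modulus. Put $\delta_0=120Ke^{-cC}$; we may assume that $\delta_0\le\theta/2$. There are three cases.
\begin{itemize}
\item If $|y_k-\lambda|\le3h/8$, then $|y_k'-y_k|\le\delta_0h$.
\item If $y_k>\lambda+3h/8$, we bound $[1-v\rho_k]$ by Lemma \ref{cartan}\,b) and get
\[
y_k'\ge\min\{y_k,\lambda+h/2\}-\delta_0h-16D>\lambda+h/4.
\]
\item If $y_k<\lambda-3h/8$, then in the same way $y_k'<\lambda-h/4$.
\end{itemize}
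The last two conclusions also hold when $y_k$ is infinite. Therefore, for $i'\le k\le l'$ and $|x-\lambda|\le h/4$,
\begin{equation}\label{impl}
y_k\le x-\delta_0h\ \Longrightarrow\ y_k'\le x\ \Longrightarrow\ y_k\le x+\delta_0h.
\end{equation}
Since $\tau(x)\in(i',l']$ for $|x-\lambda|\le h/2$, this gives \eqref{sandwich} with $\delta=\delta_0$.

\medskip
\noindent\emph{Step 3. A sharper comparison.} We mark the quantities of the preceding stage with a minus sign. Call a stage \emph{good} if it is regular, it has a regular predecessor, and $d+1\le\theta h^-/C^-$. Say that an index $k$ \emph{sits at} $x$ if
\[
y_k\le x+\theta h\qquad\text{and}\qquad k\le\tau(x-\theta h)+d.
\]
We claim the following for a good stage. If $k$ sits at some $x$ with $|x-\lambda|\le h/4$, then
\begin{equation}\label{fine}
v\rho_k\ \text{ and }\ u/\rho_j\ \ (i\le j\le k)\ \text{ are defined and $e^{-(1/2-\eta)C}$-small.}
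\end{equation}

Here $h=h^-/32$, $C\le C^-$ and $|\lambda-\lambda^-|\le h^-/8$. Put $\ell(x)=p^--(x-\lambda^-)/C^-$. Step 2 for the preceding stage, together with its regularity, gives
\[
|\tau(x)-\ell(x)|\le2\theta h^-/C^-,\qquad|x-\lambda|\le h.
\]
Suppose that $k$ sits at $x$, with $|x-\lambda|\le h/2$. Then $\tau(x+\theta h)\le k\le\tau(x-\theta h)+d$, so $|k-\ell(x)|\le4\theta h^-/C^-$. By \eqref{impl} for the preceding stage,
\[
y_k^-\le x+2\theta h^-\le L^-(k)+6\theta h^-,
\]
where $L^-$ is the function $L$ of Lemma \ref{sharp} for that stage. This applies to the index $k$ of the claim, and also to $l'$, which sits at $\lambda-h/2$. The index $l=\tau^-(\lambda^--h^-/2)$ satisfies $y^-_l\le L^-(l)+\theta h^-$ as well.

All indices in $[i,l]$ are within $3h^-/(4C^-)$ of $p^-$. Moreover, $k-i'$ and $l'-k$ are both at least
\[
(h/4-8\theta h^-)/C^-\ge h^-/(200C^-).
\]
Now $v\rho_k=Y(i,i';k,l)$ and $u/\rho_j=Y(i,j;l',l)$. Lemma \ref{sharp}, applied in the preceding frame, proves \eqref{fine}.

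For $|x-\lambda|\le h/4$ and $0<\delta\le\theta$, the indices $\tau(x-\delta h)$ and $\tau'(x)$ both sit at $x$; for the second one use \eqref{impl}. By \eqref{fine} and \eqref{change}, their levels change by at most $120Ke^{-(1/2-\eta)C}h$. So at a good stage \eqref{sandwich} holds with $\delta=120Ke^{-(1/2-\eta)C}$.

To summarize, put $\epsilon=e^{-(1/2-\eta)C}$ at a good stage and $\epsilon=e^{-cC}$ at any other. We use $\delta=120K\epsilon$ in \eqref{next}.

\medskip
\noindent\emph{Step 4. The total loss.} By \eqref{next}, $h/C$ decreases by a factor of at least $16$ at each stage. By \eqref{length}, a stage has a successor only if $2h/C\ge d+1$. So there are at most $2+\log N$ stages. The number of stages whose predecessor has $\theta h^-/C^-<d+1$ is bounded in terms of $\eta$. Every other stage that is not good is the first stage, an irregular stage, or the successor of an irregular stage.

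Suppose that the sum of the numbers $512\delta$ over the earlier stages is at most $\eta$. If $j$ irregular stages have occurred, the present one included, then
\[
C\ge(1-\eta)^3(1+\gamma)^jB\ge B/2.
\]
Since $(1/2-\eta)(1-\eta)^3\ge1/2-5\eta/2$, the sum of the numbers $\epsilon$ up to the present stage is at most
\[
(2+\log N)\,e^{-(1/2-5\eta/2)B}+K'\sum_{j\ge0}e^{-c(1+\gamma)^jB/2},
\]
where $K'$ depends only on $\eta$. As $\log N\le e^{(1/2-3\eta)B}$, this bound tends to $0$ as $B\to\infty$, uniformly in all the other data. For large $B_0$ the induction therefore closes, and
\begin{equation}\label{sum}
\sum_{\text{stages}}\epsilon\le1/100.
\end{equation}

\medskip
\noindent\emph{Step 5. Counting zeros.} Let $(n,n')$ be the last frame, so that $n'-n\le d+1$. At each stage there is $x$ such that
\begin{equation}\label{back}
|x-\lambda|\le h/5,\qquad n<\tau(x-\theta h),\qquad y_{n'}\le x+\theta h.
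\end{equation}
At the last stage we can take $x=\lambda$. If $x$ works for a stage, it works for the preceding one, by \eqref{impl} and \eqref{next}; here we use $5/32+1/160<1/5$ and $\theta/32+\delta_0\le\theta$.

In particular, $y_n>x-\theta h$ and $n'$ sits at $x$. By \eqref{rough} and \eqref{fine}, the three functions $v\rho_{n'}$, $u/\rho_n$ and $uv=u/\rho_{i'}$ are $\epsilon$-small at every stage. Put
\[
\Phi(i,l)=\frac{W_{in'}W_{nl}}{W_{il}W_{nn'}}.
\]
Then $\Phi(n,n')=1$, and by \eqref{wjk}
\[
\Phi(i',l')=\Phi(i,l)\,\frac{(1-v\rho_{n'})(1-u/\rho_n)}{1-uv}.
\]
By \eqref{sum}, $|\Phi(i_0,l_0)-1|\le1/10$ on $\A$ outside a set of content at most $3/100$.

Now work in the first frame, and write $i=i_0$, $l=l_0$. From \eqref{cramer} and $W_{il}=Q_lF_i(1-E_l/E_i)$ we obtain
\begin{equation}\label{top}
\frac{Q_{n'}F_n}{W_{nn'}}=\Phi(i,l)\,
\frac{\bigl(1+\rho_{n'}Q_i/Q_l\bigr)\bigl(1+F_l/(\rho_nF_i)\bigr)}{1-E_l/E_i}.
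\end{equation}
By \eqref{back}, $y_{n'}\le\mu+H$ and $y_n\ge\mu-H$. This is trivially true if the first frame is already the last. Apply Lemma \ref{cartan}\,a) with $t=8$. On $\A$, outside a set of content at most $1/100$,
\[
\bigl|\log|Q_l/Q_i|-\mu-BN/2\bigr|\le11N,
\]
\[
\log|\rho_{n'}|\le\mu+H+44N,\qquad\log|\rho_n|\ge\mu-H-44N.
\]

The exceptional sets meet circles whose radii fill a set of measure at most $8/100$. Choose $r\in G$ outside this set. On $|z|=r$, the last estimates and \eqref{drop} bound both $|\rho_{n'}Q_i/Q_l|$ and $|F_l/(\rho_nF_i)|$ by $\exp(55N-\eta BN/2)$. For large $B_0$, the function \eqref{top} therefore differs from $1$ by less than $1$ on that circle. So it has as many zeros as poles in $|z|<r$.

The polynomial $W_{nn'}$ has at most $\kappa n+n'-n+d$ zeros. The function $F_n$ has at least $\kappa n+1$ zeros and at most $\nu(r)$ poles in $|z|<r$. Hence $Q_{n'}$ has at most $\nu(r)+n'-n-1+d\le\nu(r)+2d$ zeros there.
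\end{proof}

\section{Row and diagonal sequences}\label{seq}
We begin with a remark that makes the radius independent of the index. Fix a closed set $G_0\subset[1,2]$, of measure at least $9/10$, that contains the modulus of no pole of $f$. Suppose that Proposition \ref{main} applies, with $G\subset G_0$, for arbitrarily large $i_0$. Infinitely many of the resulting radii lie in one component $I$ of the complement of those moduli, and $\nu$ is constant on $I$. Taking $r=\min(G_0\cap I)$, we obtain:
\begin{itemize}
\item[$(*)$] there is $r\in[1,2]$ such that infinitely many $Q_k$ have at most $\nu(r)+2d$ zeros in $|z|<r$.
\end{itemize}

For a sequence $\{R_{n,m}\}_{n\ge m}$ of incomplete approximants of type $(n,m,m^*)$, define $R_m^*(f)$ by
\[
\log R_m^*(f)=-\limsup_{n\to\infty}\frac1n\,[R_{n+1,m}-R_{n,m}].
\]
This is the radius introduced in \cite{CCL}, since the constant $A_{n,m}$ used there satisfies $\log|A_{n,m}|=[R_{n+1,m}-R_{n,m}]$. It is proved in \cite{CCL} that $R_{m^*}(f)\le R_m^*(f)\le R_m(f)$, and that $R_{n,m}\to f$ in $\sigma$-content in $|z|<R_m^*(f)$.

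\begin{thm}\label{rows}
For each $\varepsilon\in(0,1]$ there is $c_\varepsilon>0$ such that the following statements hold for every $f$ analytic at the origin and every $m\ge1$.
\begin{itemize}
\item[i)] A subsequence of $\{\pi_{n,m}\}_{n\ge m}$ converges to $f$ uniformly on the compact subsets of
\[
\Bigl\{z:\ |z|<\frac{c_\varepsilon R_m(f)}{\log^{2+\varepsilon}(m+1)}\Bigr\}
\]
that contain no pole of $f$.
\item[ii)] Let $\{R_{n,m}\}_{n\ge m}$ be incomplete approximants of type $(n,m,m^*)$. Let $\varrho>0$ be finite, with $\varrho\le c_\varepsilon R_m^*(f)/\log^{2+\varepsilon}(m+1)$. Then there is $r\in[\varrho,2\varrho]$ such that, for infinitely many $n$, the number of poles of $R_{n,m}$ in $|z|<r$ exceeds that of $f$ by at most $2(m-m^*)$.
\end{itemize}
\end{thm}

\begin{proof}
Part i) follows from ii) with $m^*=m$ and Gonchar's Lemma. If $R_m(f)=\infty$, we let $\varrho\to\infty$ and take a diagonal subsequence. We prove ii).

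Put $R=\log^{2+\varepsilon}(m+1)/(2c_\varepsilon)$ and $B=\log R-41$. Define $\varepsilon'$ by $(2+\varepsilon)(1/2-\varepsilon')=1$. If $c_\varepsilon$ is small, then for all $m$ we have $B\ge\max\{1,B_0(\varepsilon')\}$ and $\log m\le e^{(1/2-\varepsilon')B}$.

The difference $R_{n+1,m}-R_{n,m}$ is $z^{n+1}$ times a rational function of degree at most $2m$. Replacing $f(z)$ by $f(\varrho z)$ therefore changes its mean by $n\log\varrho+O(1)$. So we may assume that $\varrho=1$ and $R_m^*(f)\ge2R$.

For $s\ge1$ put $u_s=R_{(s+1)m,m}-R_{sm,m}$. This is $z^{sm+1}$ times a rational function of degree at most $2m$. By repeated use of \eqref{diff}, $[u_s]$ exceeds the largest of the means $[R_{n+1,m}-R_{n,m}]$, $sm\le n<(s+1)m$, by at most a constant depending on $m$. Thus $[u_s]+sm\log R\to-\infty$.

If $u_s\equiv0$ for all large $s$, then $R_{sm,m}=f$ for large $s$ and we are done. Otherwise there are arbitrarily large $s$ such that $u_s\not\equiv0$ and
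\[
[u_{s+j}]\le[u_s]-jm\log R,\qquad j\ge1.
\]
Fix such an $s$. Apply Lemma \ref{cartan}\,a) to $z^{sm+1}/u_s$ with $t=6$, and to $u_{s+j}/z^{(s+j)m+1}$ with $t=6+j$. On $\A$, outside a set of content less than $1/40$,
\[
|u_{s+j}/u_s|\le(2/R)^{jm}e^{36m+2jm}\le(e^{39}/R)^{jm},\qquad j\ge1.
\]

Put $i_0=sm$ and $l_0=(s+1)m$. Convergence in $\sigma$-content implies that a subsequence of $\{R_{jm,m}\}_j$ tends to $f$ at every point of almost every circle $|z|=r$, $r\in G_0$. On such circles, if they avoid the exceptional set,
\[
E_{l_0}=\sum_{j\ge1}u_{s+j},\qquad E_{i_0}=u_s+E_{l_0}.
\]
Hence $|E_{l_0}/E_{i_0}|\le4(e^{39}/R)^m<e^{-Bm}$ there. After finitely many more radii are discarded, Proposition \ref{main} applies with $N=m$ and $d=m-m^*$. The conclusion is $(*)$.
\end{proof}

Part ii) applies to each component of a row of Hermite-Pad\'e approximants, with $m=|\mathbf m|$ and $m^*=m_k$. Unlike the Montessus-type theorems of \cite{CCL,CCL2}, it makes no assumption on the number of poles of the system. Section \ref{exHP} shows that some extra poles must be allowed.

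For the rest of this section $(P_k,Q_k)$ is the chain of the approximants $\pi_{2k,k}$, normalized by $[Q_k]=0$. We first show that the error is small for at least one index in a suitable range.

\begin{lem}\label{rate}
There is an absolute constant $K_0$ with the following property. Let $R\ge100$, and let $f=g/q$ be analytic at the origin. Here $q$ is a polynomial of degree $\nu$ with $[q]=0$, and $g$ is analytic in $|z|\le R$ with $|g|\le M$. Let $N_0\ge\max\{10,\log M,(\nu+1)\log R\}$ be an integer. Then for some $l\in[N_0,2N_0^2]$ we have $|E_l|\le(K_0/R)^{2l}$ on $\A$ outside a set of content at most $1/100$.
\end{lem}

\begin{proof}
Write $g=\sum g_jz^j$. Let $s_0\ge s_1\ge\cdots$ be the singular values of the Hankel matrix $\Gamma=(4^{a+b+1}g_{a+b+1})_{a,b\ge0}$. By Cauchy's estimates, $\Gamma=\Delta X\Delta$ with $\Delta=\mathrm{diag}((8/R)^a)$ and $\|X\|\le M$. Horn's inequality for the singular values of a product \cite[Chapter II]{GK} gives
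\[
s_0\cdots s_{N-1}\le M^N(8/R)^{N(N-1)}.
\]
Take $N=N_0^2$, and suppose that $s_k>(16/R)^{2k}$ for all $N_0\le k<N$. Since $s_j\ge s_{N_0}$ for $j<N_0$, the product then exceeds $(16/R)^{N(N-1)}R^{-2N_0^2}$. This gives $N(N-1)\log2\le3N_0^3$, which is false. So $s_k\le(16/R)^{2k}$ for some $k\in[N_0,N_0^2)$.

By the min-max principle there is a unit vector $x=(x_0,\dots,x_k,0,\dots)$ with $\|\Gamma x\|\le s_k$. Put $\widetilde Q(z)=\sum_{b}x_b(z/4)^{k-b}$. One of its coefficients has modulus at least $4^{-k}(k+1)^{-1/2}$, so $[\widetilde Q]\ge-3k$. Let $\widetilde P$ be the Taylor polynomial of degree $k$ of $\widetilde Qg$, and put $\widetilde F=\widetilde Qg-\widetilde P$. The coefficient of $(z/4)^{k+1+a}$ in $\widetilde F$ is $(\Gamma x)_a$. Hence $|\widetilde F|\le2s_k$ on $|z|\le3$.

Let $l=k+\nu$. In the identity
\[
q\widetilde QF_l=Q_l\widetilde F+(Q_l\widetilde P-q\widetilde QP_l),
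\]
the left side is $O(z^{2l+1})$ and the last term is a polynomial of degree at most $2l$. So the left side is a tail of the Taylor series of $Q_l\widetilde F$, and its modulus on $\A$ is at most $6\cdot4^ls_k$. By Lemma \ref{cartan}\,a) with $t=8$, we have $|q\widetilde QQ_l|\ge e^{-25l}$ on $\A$ outside a set of content at most $1/100$. Since $R^{2\nu}\le e^{2l}$, the lemma follows.
\end{proof}

\begin{thm}\label{plane}
Let $f$ be meromorphic in $\mathbb C$ and analytic at the origin, and suppose that
\[
\liminf_{r\to\infty}\frac{\log^+\log^+T(r,f)}{\log r}<1.
\]
Then a subsequence of $\{\pi_{2n,n}\}$ converges to $f$ uniformly on every compact set that contains no pole of $f$.
\end{thm}

\begin{proof}
We may assume that $f$ is not rational. The diagonal converges to $f$ in capacity on compact sets \cite{Pom}, hence in $\sigma$-content. The hypothesis is invariant under dilations. By Gonchar's Lemma and a diagonal argument, it is therefore enough to prove $(*)$ with $d=0$.

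Write $T(r)=T(r,f)$. There are $\varepsilon\in(0,1/4)$ and arbitrarily large $R$ such that $\log T(4R)\le R^{1-4\varepsilon}$. Let $q$ be the polynomial with $[q]=0$ whose zeros are the poles of $f$ in $|z|\le2R$, and put $g=qf$. Then $\nu=\deg q\le T(4R)/\log2$, and the Poisson formula gives
\[
\log\max_{|z|=R}|g|\le3T(2R)+3\nu\log(1+2R).
\]
For large $R$, Lemma \ref{rate} applies with $N_0=\lceil R(T(4R)+1)\rceil$. The index $l$ that it provides satisfies $l\ge R$ and $\log l\le R^{1-3\varepsilon}$.

Fix any $i_0$. Since $E_{i_0}\not\equiv0$, its modulus lies between two positive constants on all the circles $|z|=r$, $r\in G_0$, apart from a set of radii of measure $1/10$. These constants do not depend on $R$. For large $R$, \eqref{drop} therefore holds on a set $G\subset G_0$ of measure at least $1/2$, with $l_0=N=l$ and $B=2\log(R/K_0)-1$. Moreover, $\log N\le e^{(1/2-\varepsilon)B}$. Proposition \ref{main} applies, and since $i_0$ is arbitrary we obtain $(*)$.
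\end{proof}

The last theorem has no hypothesis on the continuation of $f$. Its proof uses the minimum modulus theorem \cite[Chapter I]{Lev}. This says that if $\varphi$ is analytic in $|z|\le4e$, $\varphi(0)=1$ and $0<\epsilon<1$, then
\begin{equation}\label{minmod}
\log|\varphi(z)|\ge-\Bigl(2+\log\frac{3e}{2\epsilon}\Bigr)\log\max_{|\zeta|=4e}|\varphi(\zeta)|
\end{equation}
in $|z|\le2$ outside a set of content at most $8\epsilon$.

\begin{thm}\label{germ}
Let $f$ be analytic at the origin and let $\varepsilon>0$. Then, for infinitely many $n$, the approximant $\pi_{2n,n}$ has no poles in $|z|\le(\log n)^{-1-\varepsilon}$.
\end{thm}

\begin{proof}
Constant factors in the radius can be absorbed in $\varepsilon$. So we may assume that $f$ is analytic in $|z|\le10^4$, and also that it is not rational. The function $F_k$ is the tail of order $2k+1$ of the Taylor series of $Q_kf$. Cauchy's estimates give $|F_k|\le e^{-k}$ in $|z|\le20$ for large $k$. In particular,
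\[
\alpha_k:=-\log\max_{|z|=1}|F_k(z)|\ge k.
\]

Start from a large integer $n_0$. Given $n_j$, put $R_j=(\log n_j)^{1+\varepsilon}$. Let $n_{j+1}\in[n_j^2,2n_j^4]$ be the index provided by Lemma \ref{rate} for the function $f(z/R_j)$, with $R=R_j$, $q=1$ and $N_0=n_j^2$. Then $\alpha_{n_j}\ge2^{2^j}$ and $\log R_j=O(j)$. The first of these facts forces $\alpha_{n_{j+1}}\ge j^2\alpha_{n_j}$ for infinitely many $j$.

Take such a $j$, large, and write $i=n_j$, $l=n_{j+1}$, $R=R_j$. On the annulus $1/R\le|z|\le2/R$, outside a set of content at most $1/(20R)$, we have
\[
|E_l|\le(K_0/R)^{2l},\qquad|E_l|\le e^{-\alpha_l},\qquad|E_i|\ge e^{-K_1\alpha_i\log R},
\]
with $K_1$ absolute. The first bound is Lemma \ref{rate}. For the second, Schwarz's lemma gives $|F_l|\le e^{-\alpha_l}(2/R)^{2l}$. Cartan's lemma, applied to the zeros of $Q_l$ in the closed unit disk, gives $|Q_l|\ge(2000R)^{-l}$. The third bound follows from $|Q_i|\le2^i$ and \eqref{minmod}, applied with $\epsilon=1/(1000R)$ to $F_i(z_0+z)/F_i(z_0)$, where $z_0\in\T$ maximizes $|F_i|$.

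Choose $\eta\in(0,1/4)$ with $(1-\eta)(1-2\eta)>1/(1+\varepsilon)$. Multiply the first two bounds, raised to the powers $1-\eta$ and $\eta$. For large $j$ we have $\eta\alpha_l>K_1\alpha_i\log R$, and so
\[
|E_l/E_i|<e^{-Bl},\qquad B=2(1-\eta)\log(R/K_0).
\]
Also $\log l\le5R^{1/(1+\varepsilon)}\le e^{(1/2-\eta)B}$. Proposition \ref{main}, applied to $f(z/R)$ with $N=l$, gives $n>i$ such that $Q_n$ has no zeros in $|z|<1/R$. Finally, $1/R>(\log n)^{-1-\varepsilon}$.
\end{proof}

\section{Examples}\label{ex}

\subsection{Rows of Hermite-Pad\'e approximants}\label{exHP}
Part i) of Theorem \ref{rows} has no analogue for systems, even when all the functions are entire. Put $q_n=1$ for odd $n$ and $q_n=1/n$ for even $n$. Let $f_1,f_2$ be the power series whose coefficients are two independent solutions of
\[
\phi_n-\phi_{n-1}+q_n\phi_{n-2}=0,\qquad n\ge2.
\]
For $k\ge1$ the recurrence gives
\[
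\phi_{2k+1}=-q_{2k}\phi_{2k-2},\qquad\phi_{2k+2}=-q_{2k}\phi_{2k-2}-q_{2k+2}\phi_{2k}.
\]
Since $q_{2k}\to0$, both series are entire.

For $\mathbf m=(1,1)$, a common denominator of the $(n,\mathbf m)$ Hermite-Pad\'e approximant is a polynomial $Q$ of degree at most $2$ such that $z^n$ has coefficient zero in $Qf_1$ and in $Qf_2$. The Casorati determinant of the two solutions never vanishes. So $Q=1-z+q_nz^2$ is the only choice up to a constant factor. By uniqueness, $Q$ has no factor in common with both numerators.

This polynomial has a zero in $|z|\le2$ for every $n$. Hence each vector approximant has a pole there, and no subsequence converges uniformly on that disk. For all but countably many $t$, the corresponding approximants of $f_1+tf_2$ have such a pole for every $n$. They are incomplete approximants of type $(n,2,1)$ of an entire function. So the term $2(m-m^*)$ in Theorem \ref{rows}\,ii) cannot be replaced by $0$.

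\subsection{On the range of the theorems}
The function $f(z)=\exp(\cos\sqrt z)$ is entire of infinite order, and $T(r,f)\le\cosh\sqrt r$. Theorem \ref{plane} applies to it. More generally, it applies to $e^g$ for every entire $g$ of order less than $1$, and to all sums, products and quotients of such functions and of meromorphic functions of finite order, provided that the result is analytic at the origin.

Theorem \ref{plane} says nothing about functions that grow as fast as $\exp(e^z)$, or faster. The exponents in the three theorems come from adding the contents of about $\log N$ exceptional sets in Step 4 of the proof of Proposition \ref{main}. We have not shown that these exponents are best possible. In particular, Theorem \ref{rows} does not decide whether the best constants $c_m$ are bounded away from zero.

\begin{thebibliography}{99}

\bibitem{ABMS} A.I. Aptekarev, V.I. Buslaev, A. Mart\'{\i}nez-Finkelshtein, S.P. Suetin, Pad\'e approximants, continued fractions, and orthogonal polynomials, Russian Math. Surveys 66 (2011) 1049--1131.

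\bibitem{BGW} G.A. Baker, J.L. Gammel, J.G. Wills, An investigation of the applicability of the Pad\'e approximant method, J. Math. Anal. Appl. 2 (1961) 405--418.

\bibitem{BGM} G.A. Baker, P.R. Graves-Morris, Convergence of rows of the Pad\'e table, J. Math. Anal. Appl. 57 (1977) 323--339.

\bibitem{Bea} A.F. Beardon, On the location of poles of Pad\'e approximants, J. Math. Anal. Appl. 21 (1968) 469--474.

\bibitem{Bus} V.I. Buslaev, On the Baker--Gammel--Wills conjecture in the theory of Pad\'e approximants, Sb. Math. 193 (2002) 811--823.

\bibitem{BGS} V.I. Buslaev, A.A. Gonchar, S.P. Suetin, On convergence of subsequences of the $m$th row of a Pad\'e table, Math. USSR-Sb. 48 (1984) 535--540.

\bibitem{CCL} J. Cacoq, B. de la Calle Ysern, G. L\'opez Lagomasino, Incomplete Pad\'e approximation and convergence of row sequences of Hermite-Pad\'e approximants, J. Approx. Theory 170 (2013) 59--77.

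\bibitem{CCL2} J. Cacoq, B. de la Calle Ysern, G. L\'opez Lagomasino, Direct and inverse results on row sequences of Hermite-Pad\'e approximants, Constr. Approx. 38 (2013) 133--160.

\bibitem{CC} L.A. Caffarelli, X. Cabr\'e, Fully Nonlinear Elliptic Equations, Amer. Math. Soc., Providence, RI, 1995.

\bibitem{GK} I.C. Gohberg, M.G. Krein, Introduction to the Theory of Linear Nonselfadjoint Operators, Amer. Math. Soc., Providence, RI, 1969.

\bibitem{GS} M. Goldstein, W. Schlag, H\"older continuity of the integrated density of states for quasi-periodic Schr\"odinger equations and averages of shifts of subharmonic functions, Ann. of Math. 154 (2001) 155--203.

\bibitem{gon} A.A. Gonchar, On the convergence of generalized Pad\'e approximants of meromorphic functions, Math. USSR-Sb. 27 (1975) 503--514.

\bibitem{gon2} A.A. Gonchar, Poles of rows of the Pad\'e table and meromorphic continuation of functions, Math. USSR-Sb. 43 (1982) 527--546.

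\bibitem{Lev} B.Ja. Levin, Distribution of Zeros of Entire Functions, Amer. Math. Soc., Providence, RI, 1980.

\bibitem{Lub85} D.S. Lubinsky, Pad\'e tables of a class of entire functions, Proc. Amer. Math. Soc. 94 (1985) 399--405.

\bibitem{Lub89} D.S. Lubinsky, On uniform convergence of rational, Newton-Pad\'e interpolants of type $(n,n)$ with free poles as $n\to\infty$, Numer. Math. 55 (1989) 247--264.

\bibitem{Lub03} D.S. Lubinsky, Rogers-Ramanujan and the Baker-Gammel-Wills (Pad\'e) conjecture, Ann. of Math. 157 (2003) 847--889.

\bibitem{Lub18} D.S. Lubinsky, Exact interpolation, spurious poles, and uniform convergence of multipoint Pad\'e approximants, Sb. Math. 209 (2018) 432--448.

\bibitem{Mon} R. de Montessus de Ballore, Sur les fractions continues alg\'ebriques, Bull. Soc. Math. France 30 (1902) 28--36.

\bibitem{Par} O.G. Parfenov, Estimates of the singular numbers of the Carleson imbedding operator, Math. USSR-Sb. 59 (1988) 497--514.

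\bibitem{Pom} Ch. Pommerenke, Pad\'e approximants and convergence in capacity, J. Math. Anal. Appl. 41 (1973) 775--780.

\end{thebibliography}
\end{document}
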